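\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\wid}{w}

\title{On nearly extremal measures and an $o(n2^n)$ bound\\
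in the symmetric Levi--Hadwiger problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every centrally symmetric convex body in $\R^n$ can be covered by
$n2^n/(\ln n)^{1/14-o(1)}$ smaller homothetic copies of itself. The best
previous bound, of order $2^n n\ln n$, goes back to Rogers. The proof rests on a
stability theorem for the weighted problem: a measure which nearly attains the
weighted bound $2^n$ must give mass close to $2^{-n}$, on the exponential scale,
to some ball of radius $1/n$.
\end{abstract}

\section{Introduction}

\subsection{Background and Motivation}

Weighted covering numbers are the linear programming relaxation of classical
ones. Artstein-Avidan and Slomka \cite{AS} proved a duality between weighted
covering and separation, gave an inequality for rounding a weighted covering to
a classical one, and applied these to the Levi--Hadwiger problem. For centrally
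symmetric bodies the weighted problem has the sharp answer $2^n$
\cite{Nas,AS}, and rounding costs a factor of order $n\ln n$. Gorodzha
\cite{Gor} recently removed the symmetry assumption from both statements. What
separates the known bounds from the conjectured value $2^n$ is thus the cost of
rounding.

In general covering problems this cost cannot be avoided. The weighted covering
density of space is always $1$, whereas the classical density is at least $cn$
for the Euclidean ball \cite{CFR}, and at least $cn\ln n$ for certain centrally
symmetric bodies \cite{OAI}. In this note we show that the symmetric
Levi--Hadwiger problem loses only a factor $o(n)$. The reason is a dichotomy. The
part of the boundary whose weighted covering number is well below $2^n$ can
afford an expensive rounding. The remaining part is nearly discrete, and can be
rounded cheaply.

\subsection{Definitions}

Throughout, $K=-K\subset\R^n$ is a convex body and $\|\cdot\|$ is the norm with
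unit ball $K$. We write $N(A,T)$ for the least number of translates of $T$
covering $A$. The letters $C,c,C_1$ denote positive absolute constants; $C$ and
$c$ may change from line to line. We fix the parameters
\[
\delta=\frac1{n\ln^9 n},\qquad \eta=(\ln n)^{-1/14}.
\]
For a point $x$ with $\|x\|=1+\delta$, let
\[
U_x=\{u\in\R^n:\ x+su\in K\text{ for some }0<s\le1\}=\bigcup_{t\ge1}t(K-x).
\]
This is a convex set containing $K-x$. Its elements are directions which
illuminate the body $(1+\delta)K$ at $x$, with some room to spare.

\begin{defn}
A finitely supported probability measure $\nu$ on $(1+\delta)\partial K$ is
\emph{$k$-extremal} if
\begin{equation}\label{eq:ext}
\nu\{x:\ u\in U_x\}\le e^k2^{-n}\qquad\text{for every }u\in\R^n.
\end{equation}
\end{defn}

In this case $e^{-k}2^n\nu$ is $K$-separated in the sense of \cite{AS}, and its
mass is within a factor of about $e^k$ of the largest possible. The basic example
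is the uniform measure on the vertices of $(1+\delta)K$ when $K$ is a cube.

\subsection{Main Results}

Our main result says that nearly extremal measures are concentrated at the scale
$1/n$.

\begin{thm}\label{thm:main}
Let $n$ be larger than an absolute constant, and let $K\subset\R^n$ be a
centrally symmetric convex body.
\begin{enumerate}
\item[(i)] If $\nu$ is $(2\ln\ln n)$-extremal, then
$\nu(y+K/n)\ge e^{-Cn\ln\ln n}$ for some $y\in\R^n$.
\item[(ii)] If $\nu$ is $\ln(1/\eta)$-extremal, then
$\nu(y+K/n)\ge 2^{-n}e^{-C\eta n\ln\ln n}$ for some $y\in\R^n$.
\end{enumerate}
\end{thm}

For an arbitrary measure, the volume bound gives only $e^{-n\ln n-Cn}$. Since
$\eta\ln\ln n\to0$, the bound in (ii) is $(2+o(1))^{-n}$, and the cube shows that
the constant $2$ is optimal.

Here is the idea of the proof. If $X$ has law $\nu$ and $Y$ is uniform on $K$,
then $(X+Y)/2$ is nearly uniform on $K$. Adding Gaussian noise and comparing
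entropies, we find that $z\mapsto\ln\vol(K\cap(K-z))$ is nearly linear around a
typical point $x$ of $\nu$. This has two consequences. The cone of outer normals
at $x$ is wide in almost all directions, and the normal cones at nearby points
have nearly the same center. Essentially different points have disjoint normal
cones, so there are few of them.

\subsection{An application}

The following conjecture is due to Levi \cite{Levi}, Hadwiger \cite{Had}, and
Gohberg and Markus \cite{GM}.

\begin{conj}
Every convex body $K\subset\R^n$ satisfies $N(K,\inte K)\le2^n$.
\end{conj}

The number $N(K,\inte K)=\lim_{\lambda\to1^-}N(K,\lambda K)$ equals the least
number of directions which illuminate $\partial K$, see \cite{BG}. Levi settled
the planar case, and a proof for $n=3$ recently appeared in \cite{AHZ}. For
centrally symmetric bodies in high dimension, the best known bound is
\[
2^n(n\ln n+n\ln\ln n+5n).
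\]
It follows from Rogers' estimate for covering densities \cite{Rog,RZ}, and was
proved again through weighted coverings in \cite{AS}. For general bodies, after
the improvements in \cite{HSTV,CHMT}, a bound of the same order was reached in
\cite{Gor}. From Theorem \ref{thm:main} we deduce the following.

\begin{thm}\label{thm:had}
For every $n\ge3$ and every centrally symmetric convex body $K\subset\R^n$,
\[
N(K,\inte K)\le C\,n2^n\,\frac{\ln\ln n}{(\ln n)^{1/14}} .
\]
In particular, $N(K,\inte K)=o(n2^n)$ uniformly in $K$.
\end{thm}

This does not prove the conjecture: a factor $n^{1-o(1)}$ remains, and central
symmetry is used in an essential way. We have not tried to optimize the exponent
$1/14$. Remark \ref{rem:log} explains why the saving is only logarithmic.

\medskip
Section \ref{sec:ext} contains the proof of Theorem \ref{thm:main}. Sections
\ref{sub:surf} and \ref{sub:noise} collect general inequalities, Section
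\ref{sub:ent} applies them to nearly extremal measures, Section \ref{sub:cones}
studies normal cones, and Section \ref{sub:count} counts them. Theorem
\ref{thm:had} is proved in Section \ref{sec:had}.

\section{Nearly extremal measures}\label{sec:ext}

In this section $n$ is large, $k$ is either $2\ln\ln n$ or $\ln(1/\eta)$, and
$\nu$ is $k$-extremal. We normalize volume so that $\vol(K)=1$, and put
\[
\beta=\frac{1-\delta}2,\qquad\text{so that}\qquad \beta^n\ge 2^{-n}/2 .
\]
Let $X$ have law $\nu$, let $Y$ be uniform on $K$, and let $G$ be a standard
Gaussian vector, all independent. For a subspace $E$, let $P_E$ be the orthogonal
projection onto $E$ and $G_E=P_EG$. We write $|\cdot|$ for the Euclidean norm, $B$
for its unit ball, $h_A$ for the support function of $A$, and
$\wid(A)=\E h_A(G)$.

Theorem \ref{thm:main} is linearly invariant, so we may assume that $Y$ has
covariance matrix $I$. Then
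\begin{equation}\label{eq:iso}
B\subset K\subset(n+1)B,\qquad \wid(K^\circ)=\E\|G\|\le C\ln n\le\ln^2n .
\end{equation}
The inclusions are from \cite{KLS}, and the bound on $\E\|G\|$ is due to Bizeul
and Klartag \cite[Corollary 1.7]{BK}. We shall also use the inequalities of
Urysohn and Sudakov and the dual Sudakov inequality, see \cite{AGM}:
\[
\Big(\frac{\vol A}{\vol B}\Big)^{1/n}\le\frac{\wid(A)}{\E|G|},\qquad
\ln N(A,aB)\le C\frac{\wid(A)^2}{a^2},\qquad
\ln N(B,aK)\le C\frac{(\E\|G\|)^2}{a^2}.
\]
By Gaussian concentration we mean the bound
$\PP(\phi\ge\E\phi+s)\le e^{-s^2/2}$ for $1$-Lipschitz $\phi$. It holds for the
standard Gaussian measure, and for every probability measure with a log-concave
density with respect to it \cite{Led}.

\subsection{Surface measures}\label{sub:surf}

Let $A$ be a convex body. At almost every point of $\partial A$ there is a unique
outer unit normal $\mathbf n$, and we put $\xi=\mathbf n/h_K(\mathbf n)$. Thus
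$h_K(\xi)=1$ and $|\xi|\le1$. Let $S_A$ be the surface area measure on
$\partial A$ multiplied by $h_K(\mathbf n)$ and divided by the Euclidean volume
of $A$. We also regard $S_A$ as a measure on the vectors $\xi\in K^\circ$. Then
$\int\xi\,dS_A=0$ and $\int h_A(\xi)\,dS_A=n$. For every compact convex $A'$,
Minkowski's first inequality \cite{Sch} gives
$\int h_{A'}\,dS_A\ge n(\vol A'/\vol A)^{1/n}$, and hence
\begin{equation}\label{eq:mink}
\ln\frac{\vol A'}{\vol A}\le\int\big(h_{A'}(\xi)-h_A(\xi)\big)\,dS_A .
\end{equation}
Define
\[
g_A(z)=\frac{\vol(A\cap(A-z))}{\vol A},\qquad
p_A(z)=\frac12\int|\ip{\xi}{z}|\,dS_A,\qquad g=g_K .
\]
The function $g_A$ is even and log-concave, and $p_A$ is a norm. By Cauchy's
formula, $p_A(z)$ is $|z|$ times the area of $P_{z^\perp}A$ divided by the
Euclidean volume of $A$. We have
\begin{equation}\label{eq:cov}
1-p_A(z)\le g_A(z)\le e^{-p_A(z)} .
\end{equation}
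The left inequality holds because each chord parallel to $z$ loses length at most
$|z|$. The right one is \eqref{eq:mink} for $A'=A\cap(A-z)$.

\begin{lem}\label{lem:comp}
Suppose that $A\supset a+\beta K$ and $\vol A\le20e^k\beta^n$. Then $S_A$ has mass
at most $3n$, and $ce^{-k}p_K\le p_A\le Ck\,p_K$.
\end{lem}

\begin{proof}
We have $n=\int(h_A(\xi)-\ip{\xi}{a})\,dS_A\ge\beta\int dS_A$. Cauchy's formula
gives $p_A\ge p_{\beta K}/(20e^k)$, and $p_{\beta K}=p_K/\beta$. Finally, let
$t=1/(2p_{\beta K}(z))$. By \eqref{eq:cov},
$e^{-tp_A(z)}\ge g_A(tz)\ge g_{\beta K}(tz)/(20e^k)\ge1/(40e^k)$.
\end{proof}

For a measure $S$ on $K^\circ$ let $M(S)=\int\xi\otimes\xi\,dS$. Its trace is at
most the mass of $S$. Let $F$ be the span of the eigenvectors of $M(S_K)$ with
eigenvalue at most $n^{0.02}$. Since $S_K$ has mass $n$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{eq:F}
\dim F^\perp\le n^{0.98},\qquad p_K(z)\le n^{0.51}|z|\quad(z\in F).
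\end{equation}

\subsection{Gaussian noise}\label{sub:noise}

Let $W\ne0$ be a centered Gaussian vector independent of $X$ and $Y$, possibly
degenerate. Then $Y+W$ has density $f_W(v)=\PP(v-W\in K)$ and entropy
\[
\Delta(W)=\E\big[-\ln f_W(Y+W)\big]\ge0 .
\]
Note that $\Delta(tW)$ increases with $t>0$.

The next lemma is a concentration of information in the spirit of \cite{BM}, with
an error which depends on $\Delta(W)$ in place of $n$. Ehrhard's inequality was
used in a related way in \cite{PV}.

\begin{lem}\label{lem:ehr}
\begin{enumerate}
\item[(i)] If $Z$ is independent of $W$ and has density at most $2e^k\one_K$, then
\[
\E\big[-\ln f_W(Z+W)\big]\le\big(\sqrt{\Delta(W)}+C\sqrt k\big)^2 .
\]
\item[(ii)] If $\sigma\,\E p_K(G_E)\le1$, then $\Delta(\sigma G_E)\le C$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varphi$ and $\Phi$ be the standard normal density and distribution
function. Ehrhard's inequality \cite{Ehr} states that $\Phi^{-1}$ of Gaussian
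measure is concave under Minkowski combinations of convex sets. Hence
$r(v)=-\Phi^{-1}(f_W(v))$ is convex, with values in $(-\infty,\infty]$. Let
$(V,R)\in\R^n\times\R$ have density $\one_{\{t\ge r(v)\}}\varphi(t)$. Then $V$ has
density $f_W$, and $R$ has density $\varphi(t)\vol\{r\le t\}$. The last factor is
log-concave, so $R$ satisfies Gaussian concentration.

Put $\Theta=-\ln\Phi(-R)$. Given $V$, the variable $\Phi(-R)$ is uniform on
$(0,f_W(V))$. Therefore $\Theta\ge-\ln f_W(V)$ and $\E\Theta=\Delta(W)+1$. The
function $t\mapsto\sqrt{-\ln\Phi(-t)}$ is $2^{-1/2}$-Lipschitz, by the standard
bound $\varphi(t)/\Phi(-t)\le\sqrt{-2\ln\Phi(-t)}$. Consequently,
\[
\PP\big(\sqrt{-\ln f_W(V)}\ge\sqrt{\Delta(W)+1}+s\big)\le e^{-s^2}.
\]
Replacing $V$ by $Z+W$ multiplies this probability by at most $2e^k$, and (i)
follows by integration.

Now let $W=\sigma G_E$ and $t\ge0$. If $v\notin K+\sigma t(B\cap E)$, then the
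convex set $(v-K)\cap E$ is empty or at distance more than $\sigma t$ from the
origin, so $r(v)>t$. By \eqref{eq:mink},
\[
\ln\vol\{r\le t\}\le\sigma t\int|P_E\xi|\,dS_K
=\sqrt{2\pi}\,\sigma t\,\E p_K(G_E)\le3t .
\]
Thus $R$ has density at most $e^{3t}\varphi(t)$ on $t\ge0$, and $\E\Theta\le C$.
\end{proof}

\subsection{Entropy bounds}\label{sub:ent}

The vectors $\pm X/2+\beta Y$ take values in $K$. If $z\in x/2+\beta K$, then
$-2z\in K-x\subset U_x$. So by \eqref{eq:ext} and symmetry,
\begin{equation}\label{eq:dens}
\pm X/2+\beta Y\ \text{ have densities at most }\ 2e^k\one_K .
\end{equation}

\begin{prop}\label{prop:ent}
Let $\Xi_W(x)=2^n\,\E g(x+\sqrt2\,W)$. Then $\E\,\Xi_W(X)\le e^k$, and
\[
\E\ln\Xi_W(X)\ge\Delta(2W)-2\big(\sqrt{\Delta(W)}+C\sqrt k\big)^2 .
\]
\end{prop}

\begin{proof}
Since $g(x+z)=\PP(Y+z\in K-x)$, the first claim follows from \eqref{eq:ext}. For
the second, note that $\E g(x+\sqrt2\,W)=\int f_W(v)f_W(v+x)\,dv$. The vector
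$V=-x/2+\beta Y+W$ has entropy $n\ln\beta+\Delta(W/\beta)$, which is at least
$-(n+1)\ln2+\Delta(2W)$. By Jensen's inequality,
\[
\ln\Xi_W(x)\ge-\ln2+\Delta(2W)+\E\ln f_W(V)+\E\ln f_W(V+x).
\]
Average over $x$, and apply \eqref{eq:dens} and Lemma \ref{lem:ehr}(i).
\end{proof}

\begin{cor}\label{cor:ent}
Put $\eps=k/\ln n$.
\begin{enumerate}
\item[(i)] If $\dim E\ge\sqrt n$, then $\E p_K(G_E)\ge c\dim E/k$.
\item[(ii)] There is $\tau\in[n^{-0.1},2n^{-0.05}]$ such that the points $x$ with
\begin{equation}\label{eq:good}
\E g(x+\tau G_F)\ge2^{-n}e^{-C\eps\tau n}
\end{equation}
have $\nu$-measure at least $0.9$.
\end{enumerate}
\end{cor}

\begin{proof}
The two bounds of Proposition \ref{prop:ent} give
$\sqrt{\Delta(2W)}\le\sqrt{2\Delta(W)}+C\sqrt k$. With a larger $C$, this says that
$\sqrt{\Delta(W)}+C\sqrt k$ grows by a factor at most $\sqrt2$ when $W$ is
doubled. Starting from Lemma \ref{lem:ehr}(ii) and iterating, we get
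\begin{equation}\label{eq:lin}
\Delta(\sigma G_E)\le Ck\big(1+\sigma\,\E p_K(G_E)\big)
\qquad\text{for all }\sigma>0\text{ and all }E.
\end{equation}

Let $d=\dim E$. The conditional entropy of $P_EY$ given $P_{E^\perp}Y$ is at most
$\frac d2\ln(2\pi e)$, because $P_EY$ has covariance $I$. The entropy power
inequality in each fiber, together with Jensen's inequality, gives
$\Delta(G_E)\ge\frac d2\ln2$. Comparing with \eqref{eq:lin} proves (i).

Next, $\E p_K(G_F)\le n$. So by \eqref{eq:lin}, the function
$a(\sigma)=\Delta(\sigma G_F)/\sigma$ takes values in $[0,Ckn]$ for
$\sigma\ge1/n$. The interval $[n^{-0.1},n^{-0.05}]$ contains at least $c\ln n$
powers of $2$. For one of them, $a(\sigma)-a(2\sigma)\le C\eps n$, that is,
\begin{equation}\label{eq:drift}
2\Delta(\sigma G_F)-\Delta(2\sigma G_F)\le C\eps\sigma n .
\end{equation}
Let $\Xi=\Xi_{\sigma G_F}(X)$. Since $\sqrt{k\Delta(\sigma G_F)}\le Ck\sqrt n$,
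Proposition \ref{prop:ent} gives $\E\ln\Xi\ge-C\eps\sigma n$. It also gives
$\E(\ln\Xi)_+\le k+1$. Hence $\E(\ln\Xi)_-\le C\eps\sigma n$, and (ii) follows from
Markov's inequality, with $\tau=\sqrt2\,\sigma$.
\end{proof}

\subsection{Normal cones}\label{sub:cones}

For $x$ in the support of $\nu$, consider the convex bodies
\[
-x/2+\beta K\ \subset\ L_x:=K\cap(K-x)\ \subset\ A_x:=K\cap\overline{U_x}.
\]
Call $x$ \emph{sharp} if $\vol A_x\le10e^k2^{-n}$. By \eqref{eq:ext} we have
$\E\vol A_X\le e^k2^{-n}$, so the sharp points have measure at least $0.9$. For
such points, Lemma \ref{lem:comp} applies to both $L_x$ and $A_x$.

We attach two measures on $K^\circ$ to a sharp point $x$.
\begin{itemize}
\item $S_x^+$ is the part of $S_{A_x}$ carried by $\partial A_x\cap\inte K$.
\item $S_x$ is obtained from $S_{L_x}$ by replacing $\xi$ with $-\xi$ on
$\partial L_x\cap\partial K$.
\end{itemize}
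Each has mass at most $3n$. We also put
\[
\ell_x=\int\xi\,dS^+_x,\qquad D_x(\xi)=1+\delta-\ip{\xi}{x}.
\]
The function $D_x$ is non-negative on $K^\circ$. It measures how far $\xi$ is from
being a normal at $x$.

\begin{lem}\label{lem:sharp}
Let $x$ be sharp. Then:
\begin{enumerate}
\item[(i)] $\int D_x\,dS_x^+\le3\delta n$ and $\int D_x\,dS_x\le Ck$.
\item[(ii)] $M(S_x)$ has at most $n/\ln^2n$ eigenvalues below $\ln^{-7}n$.
\item[(iii)] For every compact convex $Q$,
$\ \vol\big(K\cap(\overline{U_x}+Q)\big)\le\vol(A_x)\exp\int h_Q\,dS_x^+$.
\item[(iv)] $g(x+z)\le10e^k2^{-n}e^{-\ip{\ell_x}{z}}$ for all $z$, and
$|P_F\ell_x|\le Ckn^{0.51}$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\partial A_x\cap\inte K$, the vector $\xi$ is a normal of $\overline{U_x}$.
Hence $h_{A_x}(\xi)=h_{U_x}(\xi)=\sup_{t\ge1}t(1-\ip{\xi}{x})$ is finite, which
forces $D_x(\xi)\le\delta$. At almost every other point of $\partial A_x$ we have
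$h_{A_x}(\xi)=h_K(\xi)$. This gives the first half of (i), and with
\eqref{eq:mink} it gives (iii). Taking $Q=\{-z\}$ gives the first half of (iv).
The second half follows from $\ip{\ell_x}{z}\le2p_{A_x}(z)$, Lemma \ref{lem:comp}
and \eqref{eq:F}.

Let $A'=-x/2+\beta K$. On $\partial L_x\cap\partial K$ we have
$h_{L_x}(\xi)-h_{A'}(\xi)=D_x(-\xi)/2$. On the rest of $\partial L_x$, which lies
in $\partial(K-x)$, this difference is $D_x(\xi)/2$. So \eqref{eq:mink} gives
$\int D_x\,dS_x\le2\ln(20e^k)$, completing (i).

Finally, let $E$ be the span of the eigenvectors in (ii), and suppose that
$d=\dim E>n/\ln^2n$. By Corollary \ref{cor:ent}(i), Lemma \ref{lem:comp} and the
Cauchy--Schwarz inequality,
\[
c\,e^{-k}d/k\le2\,\E p_{L_x}(G_E)=\E\int|\ip{\xi}{G_E}|\,dS_x
\le\sqrt{3nd\ln^{-7}n}.
\]
Since $e^k\le\ln^2n$, we get $d\le Ck^2n/\ln^3n$, a contradiction.
\end{proof}

In the rest of Section \ref{sub:cones} we take $k=\ln(1/\eta)$, so that
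$\eps=k\eta^{14}$. Call $x$ \emph{good} if it is sharp and satisfies
\eqref{eq:good}. The good points have measure at least $0.8$. The following lemma
is the form in which we use the near linearity of $\ln g$.

\begin{lem}\label{lem:flat}
For a suitable $C_1$ and every good $x$, the closed convex set
\[
\Gamma_x=\{z\in F:\ g(x+\tau z)\ge2^{-n}e^{-C_1\eps\tau n}\}
\]
satisfies $\E\dist(G_E,\Gamma_x)\le2n^{0.475}$ for every subspace $E\subset F$.
\end{lem}

\begin{proof}
We have $\tau^2|P_F\ell_x|^2\le Ck^2n^{-0.03}\tau n$. So Lemma
\ref{lem:sharp}(iv) gives $\E g(x+\tau G_F)^2\le4^{-n}e^{\eps\tau n}$. By
\eqref{eq:good} and the Paley--Zygmund inequality,
$\PP(G_F\in\Gamma_x)\ge e^{-C\eps\tau n}\ge e^{-\tau n}$. Gaussian concentration
then gives $\E\dist(G_F,\Gamma_x)\le\sqrt{2\tau n}\le2n^{0.475}$. The case of
$E\subset F$ follows by Jensen's inequality, as the distance to $\Gamma_x$ is a
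convex function.
\end{proof}

We now show that the normals at a good point see almost all directions.

\begin{prop}\label{prop:wide}
If $x$ is good, then $M(S_x^+)$ has at most $\eta n$ eigenvalues below
$\eta^{10}$.
\end{prop}

\begin{proof}
Suppose not. By \eqref{eq:F} there is a subspace $E\subset F$ with
$\dim E\ge\eta n/2$ on which $\ip{M(S_x^+)v}{v}\le\eta^{10}|v|^2$. Write $A=A_x$
and $t=\eta^{-3}/n$. Let $z$ be the point of $\Gamma_x$ nearest to $G_E$. By Lemma
\ref{lem:flat} and concentration, with probability at least $1-e^{-n^{0.9}}$,
\begin{equation}\label{eq:event}
|G_E|\le2\sqrt n\qquad\text{and}\qquad|z-G_E|\le3n^{0.475}.
\end{equation}

Let $Q=K\cap(K-x-tz)$. Since $g$ is log-concave, $g(x)\ge2^{-n}/2$ and $t\le\tau$,
\[
\vol Q=g(x+tz)\ge\tfrac12\,2^{-n}e^{-C_1\eps tn}\ge2^{-n}/4 .
\]
On the event \eqref{eq:event}, Lemma \ref{lem:comp} and \eqref{eq:F} give
\[
t\int|\ip{\xi}{z}|\,dS_x^+\le t\sqrt{3n}\,\eta^5|G_E|+2t\,p_A(z-G_E)\le C\eta^2 .
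\]
Both $A$ and $Q$ lie in $K\cap(\overline{U_x}+[0,-tz])$. Therefore Lemma
\ref{lem:sharp}(iii) yields $\vol(Q\setminus A)\le C\eta^2\vol A\le C\eta2^{-n}$.
But $Q$ is invariant under the reflection $u\mapsto-x-tz-u$, so
\[
\vol\big(A\cap(-x-tz-A)\big)\ge\vol Q-2\vol(Q\setminus A)\ge2^{-n}/5\ge c\eta\vol A .
\]
Put $\psi(u)=\PP(u\in-x-tz-A)$. We have shown that $\int_A\psi\ge c\eta\vol A$.
Let $z'$ be an independent copy of $z$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:overlap}
\E g_A\big(t(z-z')\big)=\frac1{\vol A}\int\psi^2\ge c\eta^2 .
\end{equation}

On the other hand, $p_K$ is $n^{0.51}$-Lipschitz on $F$. By Corollary
\ref{cor:ent}(i), concentration and \eqref{eq:event}, we have
$p_K(z-z')\ge c\eta n/k$ outside an event of probability $3e^{-n^{0.9}}$. Then
$t\,p_A(z-z')\ge c/(\eta k)$ by Lemma \ref{lem:comp}. So \eqref{eq:cov} bounds the
left side of \eqref{eq:overlap} by $e^{-c/(\eta k)}+3e^{-n^{0.9}}$. This is
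$o(\eta^2)$, because $k=\ln(1/\eta)$, and we have a contradiction.
\end{proof}

Next we find many good points whose vectors $\ell_x$ are close together. The
first step uses the fact, also central in \cite{Gor}, that $x+y=x'+y'$ is
equivalent to $x-y'=x'-y$.

\begin{prop}\label{prop:cluster}
There is a set $\cS$ of good points such that
\[
\nu(\cS)\ge2^{-n}e^{-n^{0.99}}\qquad\text{and}\qquad
\wid(\{\ell_x:x\in\cS\})\le\eta^{13}n .
\]
\end{prop}

\begin{proof}
Let $\nu'$ be the restriction of $\nu$ to the good points. Let $\pi$ be the measure
$d\nu'(x)\,d\nu'(x')\,dy$, restricted to the set where both $y$ and $y':=x+y-x'$
lie in $K$. It is invariant under exchanging $(x,y)$ with $(x',y')$. Since
$\nu'*\one_K$ is supported in $(2+\delta)K$, the mass of $\pi$ is
\[
\int(\nu'*\one_K)^2\ge0.64\,(2+\delta)^{-n}\ge2^{-n}/2 .
\]
The condition $y'\in K$ says that $-(x+y)\in K-x'$, and also that $y-x'\in K-x$. So
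by \eqref{eq:ext}, the marginal of $\pi$ on each of the pairs $(x,y)$, $(x',y)$,
$(x',y')$, $(x,y')$ is at most $e^k2^{-n}$ times the law of $(X,Y)$. By
\eqref{eq:dens}, $\E\ip{X}{Y}^2=\E|X|^2\le8e^kn$. Thus, outside a set of
$\pi$-measure $32e^{2k}n^{-0.2}2^{-n}$, the four corresponding inner products are
at most $n^{0.6}$ in absolute value. In that case
\[
|x-x'|^2=\ip{x-x'}{y'-y}\le4n^{0.6}.
\]
It follows that some Euclidean ball of radius $2n^{0.3}$ has $\nu'$-measure at
least $2^{-n}/4$.

The vectors $x$ and $\ell_x$ have length at most $3n$. By \eqref{eq:F}, the good
points of this ball split into $\exp(Cn^{0.98}\ln n)$ classes, on each of which
$P_{F^\perp}x$ and $P_{F^\perp}\ell_x$ vary by at most $1/n$. Let $\cS$ be the
heaviest class, and fix $x_0\in\cS$. For $x\in\cS$,
\[
|\ip{\ell_x}{x_0-x}|\le Ckn^{0.81}\le\eps\tau n .
\]
Let $z\in\Gamma_{x_0}$, and apply Lemma \ref{lem:sharp}(iv) at $x$ to the vector
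$x_0-x+\tau z$. We obtain $\ip{\ell_x}{z}\le C\eps n$. By Lemma \ref{lem:flat},
\[
\E\max_{x\in\cS}\ip{\ell_x}{G}\le C\eps n+Ckn^{0.51}\cdot2n^{0.475}+1
\le Ck\eta^{14}n\le\eta^{13}n .\qedhere
\]
\end{proof}

\subsection{A counting lemma}\label{sub:count}

Here $k$ may again take either of its two values. The next lemma is a volume
argument in the dual space, in the spirit of Danzer and Gr\"unbaum \cite{DG}.

\begin{lem}\label{lem:count}
Let $\cS$ be a set of sharp points.
\begin{enumerate}
\item[(i)] $N(\cS,K/n)\le e^{Cn\ln\ln n}$.
\item[(ii)] Suppose that $M(S_x^+)$ has at most $\eta n$ eigenvalues below
$\eta^{10}$ for each $x\in\cS$, and that
$\wid(\{\ell_x:x\in\cS\})\le\eta^{13}n$. Then
$N(\cS,K/n)\le e^{C\eta n\ln\ln n}$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (ii) put $m=\eta n$. In case (i) put $m=n$, and replace each $S_x^+$, and
with it $\ell_x$, by zero. In both cases $M(S_x^+)$ has at most $m$ eigenvalues
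below $\eta^{10}$, and the set $\mathcal L=\{\ell_x:x\in\cS\}$ satisfies
$\wid(\mathcal L)\le\eta^{13}n$. We must show that
$N(\cS,K/n)\le e^{Cm\ln\ln n}$.

Fix a smooth function $\chi:\R\to[-\frac12,\frac12]$ with $0\le\chi'\le1$ and
$\chi(t)=t$ for $|t|\le\frac14$. Put
\[
\theta=\delta n=\ln^{-9}n,\qquad \tilde S_x=S_x^++\theta S_x,\qquad
\Lambda_x=M(S_x^+)+\eta^{11}I .
\]
For $y\in\R^n$ write $\hat y=\eta^{12}\Lambda_x^{-1}y$, and define
\[
T_x(y)=\int\big(1+\chi(\ip{\xi}{\hat y})\big)\,\xi\,d\tilde S_x+n^{-4}\hat y .
\]
As a function of $\hat y$, this is the gradient of a smooth strictly convex
function. Hence $T_x$ is injective.

Let $y$ be uniform on $\sqrt nB$. The matrix $\eta^{12}\Lambda_x^{-1}$ has norm at
most $\eta$, so $\PP(|\ip{\xi}{\hat y}|>s)\le2e^{-s^2/(2\eta^2)}$ for every
$\xi\in K^\circ$. By Markov's inequality, the set $\Omega_x$ of those
$y\in\sqrt nB$ for which
\begin{equation}\label{eq:clip}
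\int_{\{|\ip{\xi}{\hat y}|>1/4\}}\big(1+|\ip{\xi}{\hat y}|\big)\,d(S_x^++S_x)
\le n\ln^{-10}n
\end{equation}
has at least half the volume of $\sqrt nB$. We shall pack the sets
$T_x(\Omega_x)$.

\medskip
\emph{Step 1: the sets $T_x(\Omega_x)$ are large.} Fix $y\in\Omega_x$. Let $M_y^+$
and $M_y$ be the integrals of $\chi'(\ip{\xi}{\hat y})\,\xi\otimes\xi$ against
$S_x^+$ and $S_x$. By \eqref{eq:clip}, the matrices $M(S_x^+)-M_y^+$ and
$M(S_x)-M_y$ are positive semidefinite, with trace at most $n\ln^{-10}n$. The
Jacobian of $T_x$ at $y$ is $\eta^{12n}\det J$, where
\[
J=\Lambda_x^{-1/2}\big(M_y^++\theta M_y+n^{-4}I\big)\Lambda_x^{-1/2}.
\]
We bound the eigenvalues of $J$ from below in three ways.

First, $J\succeq J_0:=\Lambda_x^{-1/2}M_y^+\Lambda_x^{-1/2}$, where
$0\preceq J_0\preceq I$ and
\[
\tr(I-J_0)\le m+\eta n+\eta^{-11}n\ln^{-10}n\le3m .
\]
So at most $6m$ eigenvalues of $J_0$ are below $\frac12$, and the product of the
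others is at least $e^{-6m}$.

Second, by Lemma \ref{lem:sharp}(ii) and the trace bounds, there is a subspace of
codimension at most $5n/\ln^2n$ on which
\[
\ip{M_yv}{v}\ge\tfrac12|v|^2\ln^{-7}n\qquad\text{and}\qquad
\ip{\Lambda_xv}{v}\le2|v|^2\ln^2n .
\]
So all but $5n/\ln^2n$ eigenvalues of $J$ are at least $\frac14\ln^{-18}n$.

Third, all eigenvalues of $J$ are at least $n^{-6}$. Since $m\ge n/\ln n$, the three
bounds together give $\det J\ge e^{-Cm\ln\ln n}$. Therefore
\begin{equation}\label{eq:large}
\vol T_x(\Omega_x)\ge e^{-Cm\ln\ln n}\vol(\eta^{12}\sqrt nB).
\end{equation}

\medskip
\emph{Step 2: they lie in a common small set.} For $y\in\Omega_x$, the
contribution of $S_x^+$ to $T_x(y)$ is $\ell_x+M(S_x^+)\hat y$, up to an error
which by \eqref{eq:clip} lies in $n\ln^{-10}n\cdot K^\circ$. We have
$|M(S_x^+)\hat y|\le\eta^{12}\sqrt n$. The contribution of $\theta S_x$ lies in
$5\theta nK^\circ$, and $n^{-4}\hat y\in K^\circ$. Hence
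\[
T_x(\Omega_x)\subset\mathcal L+\eta^{12}\sqrt nB+7\theta nK^\circ .
\]
By \eqref{eq:iso}, the value of $\wid$ on the right side is at most
$(1+C\eta)\wid(\eta^{12}\sqrt nB)$. By Urysohn's inequality, its volume is at most
$e^{C\eta n}\vol(\eta^{12}\sqrt nB)$.

Choose a maximal set $\cS_0\subset\cS$ for which the sets $T_x(\Omega_x)$ are
pairwise disjoint. By \eqref{eq:large}, it has at most $e^{Cm\ln\ln n}$ elements.

\medskip
\emph{Step 3: intersecting sets come from nearby points.} Let $x'\in\cS$. By
maximality, $T_{x'}(y')=T_x(y)=:\zeta$ for some $x\in\cS_0$ and $y,y'\in\sqrt nB$.
Put $v=x-x'$, so that $|v|\le3n$. For $\xi\in K^\circ$ we have
$\ip{\xi}{v}=D_{x'}(\xi)-D_x(\xi)$, and hence
\[
|\ip{\xi}{v}|-2D_x(\xi)\le\ip{\xi}{v}\le D_{x'}(\xi).
\]
Compute $\ip{\zeta}{v}$ from the two expressions for $\zeta$. Since
$\frac12\le1+\chi\le\frac32$, we get
\[
\frac12\int|\ip{\xi}{v}|\,d\tilde S_x
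\le3\int D_x\,d\tilde S_x+\frac32\int D_{x'}\,d\tilde S_{x'}+6n^{-2}.
\]
By Lemma \ref{lem:sharp}(i), the right side is at most $Ck\theta$. Thus
$x'\in x-\mathcal D_x$, where
\[
\mathcal D_x=\Big\{v:\ |v|\le3n,\ \int|\ip{\xi}{v}|\,d\tilde S_x\le\ln^{-8}n\Big\}.
\]

\medskip
\emph{Step 4: covering $\mathcal D_x$.} Write $\tilde M=M(\tilde S_x)$. For
$v\in\mathcal D_x$,
\[
\ip{\tilde Mv}{G}=\int\ip{\xi}{v}\ip{\xi}{G}\,d\tilde S_x
\le\ln^{-7}n+3n\int_{\{|\ip{\xi}{G}|>\ln n\}}|\ip{\xi}{G}|\,d\tilde S_x .
\]
Hence $\wid(\tilde M\mathcal D_x)\le2\ln^{-7}n$. Put $a=n^{-1/2}\ln^{-6}n$. By
Sudakov's inequality, $\mathcal D_x$ is covered by $\exp(Cn/\ln^2n)$ translates of
\[
\mathcal E=\{v:\ |v|\le6n,\ |\tilde Mv|\le2a\}.
\]
All but $m$ eigenvalues of $\tilde M$ are at least $\eta^{10}\ge1/\ln n$. By Lemma
\ref{lem:sharp}(ii), all but $n/\ln^2n$ are at least $\ln^{-16}n$. So $\mathcal E$
lies in an orthogonal product of three balls: one of radius $2a\ln n$, one of
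radius $2a\ln^{16}n$ and dimension at most $m$, and one of radius $6n$ and
dimension at most $n/\ln^2n$. With $b=a\ln^3n$, the usual volume estimate gives
\[
N(\mathcal E,bB)\le(C\ln^{13}n)^m(Cn^2)^{n/\ln^2n}\le e^{Cm\ln\ln n}.
\]
Finally, by \eqref{eq:iso} and the dual Sudakov inequality,
\[
\ln N(bB,K/n)\le C(bn\ln^2n)^2=Cn/\ln^2n .
\]
Thus $N(\mathcal D_x,K/n)\le e^{Cm\ln\ln n}$. Together with Steps 2 and 3, this
proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (i), apply Lemma \ref{lem:count}(i) to the set of all sharp points, which has
measure at least $0.9$. For (ii), let $\cS$ be the set from Proposition
\ref{prop:cluster}. By Proposition \ref{prop:wide}, Lemma \ref{lem:count}(ii)
applies to $\cS$. One of the resulting translates of $K/n$ has measure at least
$2^{-n}e^{-n^{0.99}}e^{-C\eta n\ln\ln n}$, and $n^{0.99}\le\eta n$.
\end{proof}

\begin{rem}\label{rem:log}
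The saving is logarithmic because of \eqref{eq:drift}, which was obtained by
choosing the best of about $\ln n$ scales. It says that the entropy
$\Delta(\sigma G_F)$ is nearly convex in $\sigma$ at one scale. We do not know
whether \eqref{eq:drift} holds with $\eps=n^{-c}$. Such an estimate is the natural
next step towards a bound of the form $n^{1-c}2^n$.
\end{rem}

\section{The Levi--Hadwiger problem}\label{sec:had}

\subsection{Preliminary results}

Let $\cN$ be a maximal subset of $(1+\delta)\partial K$ whose points are at mutual
distances at least $\delta/2$ in the norm $\|\cdot\|$. By comparing volumes,
\begin{equation}\label{eq:net}
\#\cN\le e^{2n\ln n},\qquad
\#\big(\cN\cap(y+2K/n)\big)\le e^{Cn\ln\ln n}\quad(y\in\R^n).
\end{equation}
Say that $u$ \emph{serves} $x\in\cN$ if $u\in U_x$. In that case $x+su\in K$ for
some $s>0$. If $\|x'-x\|\le\delta/2$, then $x'+su$ lies in the interior of
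$(1+\delta)K$. So any set of vectors which serves all of $\cN$ illuminates
$(1+\delta)K$, and its size is an upper bound for $N(K,\inte K)$.

A subset of $\cN$ is \emph{served with weight $a$} if there are finitely many
vectors $u$, with non-negative weights summing to at most $a$, such that each of
its points is served by total weight at least $1$. By Lov\'asz's inequality
\cite{Lov}, such a subset, if it has $M\ge1$ elements, is served by at most
$a(1+\ln M)$ vectors.

We use Theorem \ref{thm:main} through the following form of the duality between
weighted covering and separation.

\begin{lem}\label{lem:dual}
Suppose that every $k$-extremal measure on $\cN$ gives mass at least $1/b$ to some
translate of $K/n$. Then there is a set $\cH\subset\cN$ such that
\begin{enumerate}
\item[(i)] $\cH$ is covered by at most $2b$ sets $y+2K/n$ with $y\in\cN$;
\item[(ii)] $\cN\setminus\cH$ is served with weight $2^{n+1}e^{-k}$.
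\end{enumerate}
\end{lem}

\begin{proof}
Put $a=2^ne^{-k}$. Consider weighted coverings of $\cN$ by two kinds of sets: the
sets $\{x\in\cN:u\in U_x\}$, at cost $1/a$ each, and the sets $\cN\cap(y+K/n)$, at
cost $1/b$ each. This is a finite linear program. Its dual asks for the largest
mass of a measure on $\cN$ which gives each set at most its cost. If such a measure
had mass more than $1$, its normalization would be $k$-extremal and would give
every translate of $K/n$ mass less than $1/b$. So there is a weighted covering of
cost at most $1$. Its sets of the first kind have total weight at most $a$, and
those of the second kind at most $b$.

Let $\cH$ be the set of points which receive weight at least $\frac12$ from sets of
the second kind. Doubling the weights of the first kind gives (ii). Take a maximal
subset of $\cH$ with mutual distances greater than $2/n$. A translate of $K/n$
contains at most one of its points, so it has at most $2b$ points. This gives (i).
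\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thm:had}]
By Rogers' bound and a choice of $C$, we may assume that $n$ is large. Put
$\omega=\eta\ln\ln n$. Apply Lemma \ref{lem:dual} with each of the two parts of
Theorem \ref{thm:main}, and let $\cH_1$ and $\cH_2$ be the resulting sets. We serve
three parts of $\cN$ separately.

The set $\cN\setminus\cH_1$ is served with weight $2^{n+1}/\ln^2n$. By
\eqref{eq:net} and Lov\'asz's inequality, it is served by $Cn2^n/\ln n$ vectors.

The set $\cH_1\setminus\cH_2$ is served with weight $2^{n+1}\eta$. By Lemma
\ref{lem:dual}(i) and \eqref{eq:net}, it has at most $e^{Cn\ln\ln n}$ points. It is
therefore served by $C\omega n2^n$ vectors.

The set $\cH_2$ is covered by $2^{n+1}e^{C\omega n}$ sets $y+2K/n$ with
$\|y\|=1+\delta$. If
\[
u\in-y/2+\big(\tfrac12-\tfrac3n\big)K,
\]
then $u\in K$ and $y+u\in(1-2/n)K$, so $u$ serves every point of $\cN$ in $y+2K/n$.
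A uniform random point $u$ of $K$ has this property with probability at least
$c2^{-n}$. Take $\lceil C\omega n2^n\rceil$ independent such points, with $C$ large
enough. The expected number of sets $y+2K/n$ which are missed is at most
$2^{n+1}$, so some choice misses at most that many. Each missed set is served by
the single vector $-y$.

Altogether, $\cN$ is served by at most
\[
Cn2^n/\ln n+C\omega n2^n+2^{n+1}\le C\,n2^n\,\frac{\ln\ln n}{(\ln n)^{1/14}}
\]
vectors, as required.
\end{proof}

\end{document}
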